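\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\SF}{\mathscr{F}}
\newcommand{\SG}{\mathscr{G}}
\newcommand{\SA}{\mathscr{A}}
\newcommand{\SP}{\mathscr{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\ct}{\mathsf{c}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\gys}{\mathrm{gys}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\cL}{c_{\mathrm{Lag}}}

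\begin{document}

\title{Lagrangian Capacity of the Ball via Microlocal Sheaf Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every closed Lagrangian $L \subset \bC^n$, $n \geq 3$, bounds a disk of positive symplectic area at most $\pi\,\diam(L)^2/8$. The constant is sharp, and nothing is assumed about the topology or the Maslov class of $L$. Thus the Lagrangian capacity of the ball of radius $r$, defined using all closed Lagrangians, is $\pi r^2/2$. We also show that the capacity of $B^{2k}(r) \times \bC^m$ is $\pi r^2/2$ for $k \geq m+3$ and $\pi r^2$ for $k \leq m$, and we obtain sharp bounds on lengths of Reeb chords. The proof applies the doubling construction for noncompact Legendrians to the periodic lift of $L$, and studies the action filtration on the symmetric square of the resulting sheaf.
\end{abstract}

\maketitle

\section{Introduction}

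\subsection{Context of Lagrangian capacities}
The goal of this paper is to determine how large a closed Lagrangian in a Euclidean ball can be, when its size is measured by symplectic areas and its topology is arbitrary.

For a closed connected embedded Lagrangian $L \subset \bC^n$ and an open set $U \subset \bC^n$, let
$$A_{\min}(L) = \inf\{\omega(\beta) \mid \beta \in \pi_2(\bC^n, L),\ \omega(\beta) > 0\}, \qquad \cL(U) = \sup_{L \subset U} A_{\min}(L).$$
Gromov \cite{Gromov} proved that $A_{\min}(L)$ is finite. By work of Sikorav \cite{Sikorav} and Chekanov \cite{Chekanov}, the cylinder $B^2(r) \times \bC^{n-1}$ has capacity $\pi r^2$, where $B^{2k}(r)$ denotes the open ball of radius $r$. On the other hand, for $n \geq 2$ the Lagrangian
$$Q_n(r) = \{e^{i\phi}x \mid \phi \in \bR,\ x \in \bR^n,\ |x| = r\}$$
(see \cite{Polterovich}) has $A_{\min} = \pi r^2/2$. This gives the bounds
\begin{equation}\label{eq:old}
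\pi r^2/2 \leq \cL(B^{2n}(r)) \leq \pi r^2,
\end{equation}
which appear in the study of this capacity by Swoboda--Ziltener \cite{SZ1,SZ2}.

Much more is known when the topology of $L$ is restricted.

\begin{theorem}[Cieliebak--Mohnke {\cite[Theorem 1.1]{CM}}]\label{thm:CM}
Normalize $\mathbb{CP}^n$ so that a line has area $S$. Every closed Lagrangian in $\mathbb{CP}^n$ that admits a metric of nonpositive curvature bounds a disk with area in $(0, S/(n+1)]$.
\end{theorem}

Cieliebak--Mohnke deduced that the supremum over Lagrangian \emph{tori} in $B^{2n}(r)$ is $\pi r^2/n$. This computation has since been extended to toric domains \cite{Pereira,FaisalLi}. The example $Q_n(r)$ shows that these bounds fail for general Lagrangians. Without topological assumptions, Ziltener \cite{Ziltener} proved the bound $S/2$ in $\mathbb{CP}^n$. That does not improve \eqref{eq:old}, because the disk may cross the hyperplane at infinity. To our knowledge, \eqref{eq:old} has remained the best estimate for every $n \geq 3$.

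\subsection{Minimal area and diameter}
Our first result is an isodiametric inequality.

\begin{theorem}\label{thm:diam}
Let $L \subset \bC^n$ be a closed connected Lagrangian and $n \geq 3$. Then
$$A_{\min}(L) \leq \frac{\pi}{8}\,\diam(L)^2.$$
Equality holds for $Q_n(r)$.
\end{theorem}

For $n = 1$ the optimal constant is $\pi/4$, by the isodiametric inequality in the plane. Displacement energy gives this same constant $\pi/4$ in all dimensions. The theorem improves it by a factor of two, which closes the gap in \eqref{eq:old}.

\begin{theorem}\label{thm:ball}
For every $n \geq 2$ we have $\cL(B^{2n}(r)) = \pi r^2/2$.
\end{theorem}

The case $n = 2$ follows from Theorem \ref{thm:CM}, so the new cases are $n \geq 3$.

\subsection{Lagrangians in partial cylinders}
It is enough to confine $L$ in slightly more than half of the coordinates, and half of them is not enough.

\begin{theorem}\label{thm:cylinder}
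Let $k \geq 1$ and $m \geq 0$. Then
$$\cL(B^{2k}(r) \times \bC^m) = \begin{cases} \pi r^2/2, & k \geq m+3, \\ \pi r^2, & k \leq m. \end{cases}$$
\end{theorem}

\begin{remark}
We do not determine the capacity when $m \geq 1$ and $k \in \{m+1, m+2\}$, and we do not prove Theorem \ref{thm:diam} for $n = 2$. Remark \ref{rem:degree} explains where the threshold comes from.
\end{remark}

\subsection{Lengths of Reeb chords}
The upper bounds above come from one statement about Legendrians. Write $\bC^n = T^*\bR^n$ with coordinates $x + ip$, and equip $\bC^n \times \bR/b\bZ$, $b > 0$, with the contact form $dt + p\,dx$. A Reeb chord is a Reeb trajectory of positive length with both ends on the Legendrian. The two ends may coincide.

\begin{theorem}\label{thm:chord}
Let $n = k+m$ with $k \geq m+3$. Let $\Lambda \subset \bC^n \times \bR/b\bZ$ be a closed Legendrian whose projection to $\bC^k$ has diameter $D$. Then $\Lambda$ has a Reeb chord of length at most $\pi D^2/8$.
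\end{theorem}

\begin{corollary}\label{cor:chord}
Let $n \geq 3$. A closed Legendrian $\Lambda$ has a Reeb chord of length at most $\pi D^2/8$ in each of the following situations:
\begin{enumerate}
\item $\Lambda \subset \bC^n \times \bR$, and its Lagrangian projection has diameter $D$;
\item $\Lambda$ lies in the boundary of a smooth compact starshaped domain in $\bC^n$ of diameter $D$.
\end{enumerate}
In both cases the constant $\pi/8$ is optimal.
\end{corollary}

\subsection{Doubling and symmetric squares}
We follow the approach to sheaf quantization of noncompact Legendrians in Li \cite{Li}, which builds on Guillermou \cite{Gui}. One first constructs a sheaf on two nearby copies of the Legendrian, using a tubular neighbourhood of positive radius. One then pushes the copies apart by the Reeb flow. For the Lagrangian cobordisms of \cite{Li} there are no Reeb chords, and one copy can be sent to infinity. For the periodic lift of $\Lambda$ we must stop at the length $a$ of the shortest chord. The family of doubled sheaves then gives a persistence module containing a class that survives for time almost $a$. Asano--Ike \cite{AsanoIke} used such a family to bound displacement energy from below.

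The new step is to take the symmetric square. There the class survives equivariantly for time almost $2a$. On the other hand, the involution $(z_1, z_2) \mapsto (z_2, z_1)$ is the rotation of $z_1 - z_2$ by the angle $\pi$, and this rotation costs energy $\pi D^2/4$. If $2a > \pi D^2/4$, comparing the two facts produces a nonzero element of negative degree in $H^*(\bZ/2\bZ; \mathbb{F}_2)$, which is absurd.

The ingredients of this step have precedents. The rotation of $z_1 - z_2$ is used for the rectangular peg problem by Greene--Lobb \cite{GL} and Asano--Ike \cite{AIpeg}. Equivariant squares and their effect on barcodes appear in Floer theory in Seidel \cite{Seidel} and Shelukhin \cite{Shelukhin}. The sheaf kernel of a rotation, together with equivariant cohomology, is used by Chiu \cite{Chiu} for contact non-squeezing.

\section{Geometric Preliminary of Periodic Legendrians}\label{sec:geom}

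This section collects the elementary geometry needed for the doubling construction.

\subsection{Rational Lagrangians and periodic Legendrians}
Let $L \subset \bC^n$ be a closed connected Lagrangian. The areas of disks with boundary on $L$ are the periods of $p\,dx|_L$. They form a nonzero subgroup of $\bR$ by \cite{Gromov}. If it is dense, then $A_{\min}(L) = 0$. Otherwise it equals $b\bZ$ with $b = A_{\min}(L)$. A primitive of $-p\,dx|_L$ modulo $b$ then lifts $L$ to a Legendrian in $\bC^n \times \bR/b\bZ$. Since $L$ is embedded, the shortest Reeb chord of this lift has length $b$.

Now let $\Lambda \subset \bC^n \times \bR/b\bZ$ be any closed Legendrian, and let $a \in (0, b]$ be the length of its shortest Reeb chord. Its preimage $\widetilde\Lambda \subset J^1(\bR^n)$ is noncompact, and
\begin{equation}\label{eq:gap}
(x, p, t_1), (x, p, t_2) \in \widetilde\Lambda \quad \Longrightarrow \quad t_1 = t_2 \ \text{ or } \ |t_1 - t_2| \geq a.
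\end{equation}
The standard metric on $J^1(\bR^n)$ is complete and invariant under translation in $t$, and $\Lambda$ is compact. Hence $\widetilde\Lambda$ has a tubular neighbourhood of positive radius.

\begin{lemma}\label{lem:sard}
For each $x \in \bR^n$, the set of $t$ such that $(x, p, t) \in \widetilde\Lambda$ for some $p$ is closed and has measure zero.
\end{lemma}
\begin{proof}
The set is closed since $\Lambda$ is compact. Locally $\widetilde\Lambda$ has a generating function, and the values of $t$ over $x$ are critical values of its restriction to a fiber. Apply Sard's theorem.
\end{proof}

\subsection{Legendrian movie of the double}
We identify $(x, p, t) \in J^1(\bR^n)$ with the ray of covectors $\tau(p\,dx + dt)$, $\tau > 0$. Let $T_s$ be translation by $s$ in the variable $t$. For $0 < s < a$ the Legendrians $\Lambda$ and $T_s\Lambda$ are disjoint. Choose a smooth family of contact Hamiltonians $h_s$, $s \in (0,a)$, supported in a fixed compact set, with $h_s = 0$ near $\Lambda$ and $h_s = 1$ near $T_s\Lambda$. Its flow induces the Legendrian isotopy $\Lambda \cup T_s\Lambda$.

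Extend $h_s$ by zero to the cosphere bundle of $\bR^n \times \bR/b\bZ$ and lift it to the cosphere bundle of $\bR^n \times \bR$. The flow is complete because it is lifted from a compactly supported one. Put $X = \bR^n \times (0, a)$. The movie of $\widetilde\Lambda \cup T_s\widetilde\Lambda$ is the following subset of $T^*(X \times \bR)$:
\begin{equation}\label{eq:movie}
\Sigma = \big\{\big(x, s, t + js;\ \tau(p\,dx - j\,ds + dt)\big) \mid (x, p, t) \in \widetilde\Lambda,\ s \in (0,a),\ j \in \{0, 1\},\ \tau > 0\big\}.
\end{equation}

\section{Sheaf Quantization of Periodic Legendrians}\label{sec:quant}

In this section we turn the absence of short Reeb chords into a long-lived class in a persistence module. The terminology in the statement is explained in Section \ref{sec:prelim}.

\begin{theorem}\label{thm:long}
Let $\Lambda$, $a$, $X$ and $\Sigma$ be as in Section \ref{sec:geom}, and let $0 < \ell < a$. There exist $\SF \in \cT(X)$ with $\dot{SS}(\SF) \subset \Sigma$, a sheaf $\SF' \in Sh(X \times \bR)$, and a nonzero local section of $\langle \SF', \SF\rangle$ that is divisible by $\ct_\ell$.
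\end{theorem}

\subsection{Preliminary in microlocal sheaf theory}\label{sec:prelim}
Throughout, $\Bbbk = \mathbb{F}_2$, and $Sh(M)$ is the unbounded derived category of sheaves of $\Bbbk$-vector spaces on $M$. All functors are derived. We write $SS$ for the singular support and $\dot{SS}$ for its part outside the zero section.

We use the standard estimates for singular supports of external products, proper direct images, non-characteristic inverse images, tensor products and duals \cite[Propositions 5.4.1, 5.4.4, 5.4.13, 5.4.14]{KS}, and direct sums \cite[Exercise V.7]{KS}. We also use the microlocal Morse lemma \cite[Corollary 5.4.19]{KS}. For unbounded complexes see \cite{RS} and the conventions of \cite{NS}. On the real line the Morse lemma says the following. If $\SP \in Sh(\bR)$ and $SS(\SP) \subset \{\tau \geq 0\}$, then for $t < t' < t'' \leq +\infty$,
\begin{equation}\label{eq:morse}
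\Gamma_c([t, t''); \SP) = 0, \qquad \Gamma((t, t''); \SP) \xrightarrow{\sim} \Gamma((t', t''); \SP).
\end{equation}

Periodicity can replace properness in the estimate for direct images.

\begin{lemma}\label{lem:periodic}
Let $\SG \in Sh(M \times \bR)$. Suppose $SS(\SG)$ lies in a closed conic set $C$ that is invariant under translation by some $b > 0$. Then, for the projection $\pi$ to $M$,
$$SS(\pi_!\SG) \subset \{(y; \eta) \mid (y, t; \eta, 0) \in C \text{ for some } t\}.$$
\end{lemma}
\begin{proof}
The $!$-direct image of $\SG$ on $M \times \bR/b\bZ$ is locally a direct sum of translates of $\SG$. So its singular support lies in $C/b\bZ$. The remaining projection is proper.
\end{proof}

For sheaves on $M \times \bR$, let $\star$ denote the tensor product over $M$ combined with $!$-convolution along $\bR$. The Tamarkin category $\cT(M)$ \cite{Tam,GS} consists of the sheaves $\SF \in Sh(M \times \bR)$ for which $\SF \star \Bbbk_{[0, \infty)} \to \SF$ is an isomorphism. Equivalently,
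\begin{equation}\label{eq:tam}
\Gamma_c(\{y\} \times (-\infty, t); \SF) = 0 \quad \text{for all } (y, t).
\end{equation}
In particular, $\SF \in \cT(M)$ vanishes on any line $\{y\} \times \bR$ along which it is locally constant. For $\ell \geq 0$, the restriction $\Bbbk_{[-\ell, \infty)} \to \Bbbk_{[0, \infty)}$ induces the continuation map
$$\ct_\ell: T_{-\ell}\SF \longrightarrow \SF.$$
Its fiber has stalk $\Gamma_c(\{y\} \times (t, t+\ell]; \SF)$ at $(y, t)$. Hence $\ct_\ell$ is an isomorphism at $(y, t)$ if $\SF$ is constant along $\{y\} \times [t, t+\ell]$.

For $\SF', \SF \in Sh(M \times \bR)$, let $\langle \SF', \SF\rangle \in Sh(\bR)$ be the $!$-direct image of $\SF' \star \SF$ along $M$. If $\SF \in \cT(M)$, then $\langle \SF', \SF\rangle \in \cT(\mathrm{pt})$, and $\langle \SF', -\rangle$ commutes with $\ct_\ell$. We regard $\langle \SF', \SF\rangle$ as a persistence module.

\begin{definition}\label{def:local}
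Let $\SF \in \cT(M)$ and $N = \dim M$. Let $U \subset M$ be an open ball, let $I, I' \subset \bR$ be bounded open intervals, and put $J = I + I'$. A pair of morphisms $e: \Bbbk_{U \times I} \to \SF$ and $e': \Bbbk_{U \times I'}[N+1] \to \SF'$ induces
$$v_0 = \langle e', e\rangle: \Bbbk_J \simeq \langle \Bbbk_{U \times I'}[N+1], \Bbbk_{U \times I}\rangle \longrightarrow \langle \SF', \SF\rangle.$$
We call $v_0$ a \emph{local section}. It is \emph{nonzero} if its germ at some point of $J$ is nonzero. It is \emph{divisible by $\ct_\ell$} if $v_0 = \ct_\ell \circ v$ for some $v: \Bbbk_J \to T_{-\ell}\langle \SF', \SF\rangle$.
\end{definition}

\subsection{Doubling for periodic Legendrians}
We need two known results. In the first, $\mu Sh_{\widetilde\Lambda}$ denotes the Kashiwara--Schapira stack.

\begin{theorem}[Li {\cite[Theorem 3.7]{Li}}, following \cite{Gui}; compare \cite{NS,KuoLi}]\label{thm:doubling}
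Let $\widetilde\Lambda \subset J^1(\bR^n)$ be a smooth Legendrian with a tubular neighbourhood of positive radius. For small $\epsilon > 0$ there is a fully faithful doubling functor from $\mu Sh_{\widetilde\Lambda}(\widetilde\Lambda)$ to sheaves on $\bR^n \times \bR$ with $\dot{SS}$ contained in $T_{-\epsilon}\widetilde\Lambda \cup T_\epsilon\widetilde\Lambda$. By its construction, microlocalization along either copy recovers the original object up to a shift.
\end{theorem}

\begin{theorem}[Guillermou--Kashiwara--Schapira {\cite[Proposition 3.12]{GKS}}]\label{thm:GKS}
Consider a contact isotopy of the cosphere bundle of $M$, parametrized by an open interval, and a closed subset of the cosphere bundle. Restriction to any one time is an equivalence from sheaves with $\dot{SS}$ in the movie of that subset to sheaves with $\dot{SS}$ in its position at that time.
\end{theorem}

\begin{proposition}\label{prop:family}
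There exists $\SF \in \cT(X)$ with $\dot{SS}(\SF) \subset \Sigma$ that is constant and nonzero on some open subset of $X \times \bR$.
\end{proposition}
\begin{proof}
Over $\mathbb{F}_2$, the stack $\mu Sh_{\widetilde\Lambda}$ is locally the stack of local systems of complexes. Its transition functors are the shifts prescribed by the Maslov class \cite{Gui,NS}. The shift-invariant complex $\bigoplus_{i \in \bZ}\Bbbk[i]$ therefore defines a nonzero global object. Apply Theorem \ref{thm:doubling} to this object, translate by $\epsilon$, and apply Theorem \ref{thm:GKS} to the flow of $h_s$. We obtain $\SF_0 \in Sh(X \times \bR)$ with $\varnothing \neq \dot{SS}(\SF_0) \subset \Sigma$.

Let $\SF = \SF_0 \star \Bbbk_{[0, \infty)} \in \cT(X)$. The fiber of $\SF \to \SF_0$ is $\SF_0 \star \Bbbk_{(0, \infty)}$. By \eqref{eq:morse} we have $\SF_0 \star \Bbbk_{(-\infty, 0]} = 0$, so this fiber is $\SF_0 \star \Bbbk_{\bR} = \pi^{-1}\pi_!\SF_0$, where $\pi$ is the projection to $X$. It is locally constant by Lemma \ref{lem:periodic}, since $\tau > 0$ on $\Sigma$. Thus $\dot{SS}(\SF) = \dot{SS}(\SF_0)$, and in particular $\SF \neq 0$.

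The sheaf $\SF$ is locally constant outside the front of $\Sigma$. Suppose it vanishes there. Its restriction $\SP$ to a vertical line has $SS(\SP) \subset \{\tau \geq 0\}$, and $\SP$ has nowhere dense support by Lemma \ref{lem:sard}. By \eqref{eq:morse}, $\Gamma((t, t''); \SP) = 0$ whenever $t''$ is outside the support. Such intervals form a basis of the topology, so $\SP = 0$. This contradicts $\SF \neq 0$.
\end{proof}

\subsection{Persistence module of the doubling}
Fix $\SF$ as in Proposition \ref{prop:family}, and let $\SF^\vee = \mathscr{H}om(\SF, \Bbbk)$. For small $\epsilon > 0$, let $\Bbbk_\epsilon$ be the constant sheaf on the open set $\{\epsilon < s < a - \epsilon\} \subset X \times \bR$, extended by zero. With $\iota(x, s, t) = (x, s, -t)$, define
$$\SF' = \iota^{-1}(\SF^\vee \otimes \Bbbk_\epsilon)[n+2], \qquad \SA = \langle \SF', \SF\rangle.$$
The stalks of $\SA$ are
\begin{equation}\label{eq:stalk}
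\SA_t = \Gamma_c\big(X \times \bR;\ \SF^\vee \otimes \Bbbk_\epsilon \otimes T_{-t}\SF\big)[n+2].
\end{equation}

\begin{lemma}\label{lem:constant}
The sheaf $\SA$ is locally constant on $(0, a - \epsilon)$.
\end{lemma}
\begin{proof}
Up to a shift, $\SA$ is the $!$-direct image along $(x, s, t')$ of the tensor product of $\SF^\vee(x, s, t')$, $\SF(x, s, t' + t)$ and $\Bbbk_\epsilon$. By \eqref{eq:movie}, a sum of covectors from the singular supports of the three factors has the form
$$-\tau_1(p_1\,dx - j_1\,ds + dt') + \tau_2(p_2\,dx - j_2\,ds + dt' + dt) + \nu\,ds, \qquad \tau_1, \tau_2 \geq 0.$$
Here $\nu > 0$ is possible only at $s = a - \epsilon$, and $\nu < 0$ only at $s = \epsilon$. The sum vanishes only if $\tau_2 = \tau_1 = \nu = 0$. So the tensor product is non-characteristic, and its singular support consists of such sums.

This bound is periodic in $t'$. The support is bounded in $x$, because $\SF$ vanishes wherever $x$ is outside the projection of $\Lambda$. It is also contained in $\{\epsilon \leq s \leq a - \epsilon\}$. We may therefore apply Lemma \ref{lem:periodic} and then the estimate for proper maps. A nonzero covector in $SS(\SA)$ at $t$ requires
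$$\tau_1 = \tau_2 > 0, \qquad p_1 = p_2, \qquad \nu = \tau_1(j_2 - j_1), \qquad t = (t_2 - t_1) + (j_2 - j_1)s,$$
where $(x, p_i, t_i) \in \widetilde\Lambda$. According as $j_2 - j_1$ is $0$, $1$ or $-1$, we get
$$t = t_2 - t_1, \qquad t = t_2 - t_1 + a - \epsilon, \qquad \text{or} \qquad t = t_2 - t_1 - \epsilon.$$
By \eqref{eq:gap}, none of these lies in $(0, a - \epsilon)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:long}]
After shifting $\SF$, we may assume that it is constant with $H^0 \neq 0$ on $U \times (t_* - \delta, t_* + 2\delta)$, where $U$ is a relatively compact ball in $X$. Decrease $\delta$, and then choose $\epsilon$, so that $2\delta + \ell < a - \epsilon$ and $U \subset \{\epsilon < s < a - \epsilon\}$. Put
$$I_* = (t_* - \delta/2, t_* + \delta/2), \qquad I = I_* + \delta, \qquad I' = -I_*, \qquad O = U \times I_*.$$
Then $J = I + I' = (0, 2\delta)$.

Choose a nonzero section $e: \Bbbk_{U \times I} \to \SF$. The map $\ct_\delta$ is an isomorphism over $O$, so $\ct_\delta \circ T_{-\delta}e$ is a nonzero section of the constant sheaf $\SF|_O$. Choose a morphism $\SF|_O \to \Bbbk_O$ that sends this section to $1$. It defines a morphism $\Bbbk_O \to \SF^\vee \otimes \Bbbk_\epsilon$, and hence $e': \Bbbk_{U \times I'}[n+2] \to \SF'$. Let $v_0 = \langle e', e\rangle$.

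By \eqref{eq:stalk}, the evaluation $\SF^\vee \otimes \SF \to \Bbbk$ induces a map $\SA_0 \to \Gamma_c(X \times \bR; \Bbbk)[n+2]$. The germ of $v_0$ at $\delta$, followed by $\ct_\delta$ and by this map, is
$$\Gamma_c(O; \Bbbk)[n+2] \longrightarrow \SA_\delta \longrightarrow \SA_0 \longrightarrow \Gamma_c(X \times \bR; \Bbbk)[n+2].$$
By our choice of $e'$ this composition is extension by zero, which is an isomorphism $\Bbbk \to \Bbbk$. So $v_0$ is nonzero. Finally, Lemma \ref{lem:constant} shows that $\ct_\ell: T_{-\ell}\SA \to \SA$ is an isomorphism over $J$. So $v_0$ is divisible by $\ct_\ell$.
\end{proof}

\section{Action Filtration and Symmetric Squares}\label{sec:square}

We now bound the divisibility of a local section in terms of the diameter of the singular support. Nothing in this section requires the singular support to be Lagrangian.

\begin{theorem}\label{thm:short}
Let $X = \bR^k \times Y$, where $Y \subset \bR^d$ is convex and open and $k \geq d + 2$. Let $B \subset T^*\bR^k$ be a compact set of diameter $D$. Suppose $\SF \in \cT(X)$ satisfies, for some constant $C$,
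$$\dot{SS}(\SF) \subset \{(x, y, t; \tau p, \tau\zeta, \tau) \mid \tau > 0,\ (x, p) \in B,\ |\zeta| \leq C\}.$$
If for some $\SF'$ a nonzero local section of $\langle \SF', \SF\rangle$ is divisible by $\ct_\ell$, then $\ell \leq \pi D^2/8$.
\end{theorem}

\subsection{Equivariant sheaves and symmetric squares}
Let $C_2$ be the group of order two. If $C_2$ acts on $M$, let $Sh^{C_2}(M)$ be the derived category of equivariant sheaves of $\Bbbk$-vector spaces. Define $\cT^{C_2}(M)$ by \eqref{eq:tam}, with trivial action on $\bR$. Tensor products, and the functors $f^{-1}$ and $f_!$ for equivariant maps, commute with forgetting the action. Isomorphisms can be checked after forgetting the action. A constant sheaf of rank one over $\mathbb{F}_2$ has only one equivariant structure, so no orientation characters will appear.

We have $H^*(C_2; \Bbbk) = \Bbbk[u]$ with $\deg u = 1$. Tensoring with $u: \Bbbk \to \Bbbk[1]$ gives morphisms $u: \SG \to \SG[1]$. They commute with all morphisms and with all the operations above.

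Let $M$ be an invariant convex open subset of a representation of $C_2$. Let $M_0$ be its intersection with an invariant subspace whose quotient is a sum of $i$ sign representations. There are restriction and Gysin morphisms
$$\res: \Bbbk_M \to \Bbbk_{M_0}, \qquad \gys: \Bbbk_{M_0} \to \Bbbk_M[i].$$
Both $M$ and $M_0$ contract equivariantly to a point, and both compositions are the Euler class of the normal bundle:
\begin{equation}\label{eq:euler}
\gys \circ \res = u^i, \qquad \res \circ \gys = u^i.
\end{equation}
Tensoring with any equivariant sheaf $\SG$, we get natural maps $\SG \to \SG \otimes \Bbbk_{M_0} \to \SG[i]$ satisfying the same identities.

For $\SF \in Sh(M \times \bR)$, define its \emph{symmetric square}
$$\SF^{(2)} = \mathrm{add}_!(\SF \boxtimes \SF) \in Sh^{C_2}(M^2 \times \bR),$$
where $\mathrm{add}(y_1, t_1, y_2, t_2) = (y_1, y_2, t_1 + t_2)$ and $C_2$ exchanges the factors. Over a field, $\SF \mapsto \SF \boxtimes \SF$ preserves quasi-isomorphisms of complexes. So the symmetric square is a functor on derived categories, although it is not additive.

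\begin{lemma}\label{lem:square}
Symmetric squares have the following properties.
\begin{enumerate}
\item $\langle \SF', \SF\rangle^{(2)} \simeq \langle \SF'^{(2)}, \SF^{(2)}\rangle$, naturally in $\SF'$ and $\SF$.
\item If $\SF \in \cT(M)$, then $\SF^{(2)} \in \cT^{C_2}(M^2)$ and $(\ct_\ell)^{(2)} = \ct_{2\ell}$.
\item For an open set $U$ and an open interval $I$, we have $\Bbbk_{U \times I}^{(2)} \simeq \Bbbk_{U^2 \times 2I}[-1]$.
\item For an open interval $J$ and $t_0 \in J$, the square of the restriction $\Bbbk_J \to \Bbbk_{\{t_0\}}$ is
$$u \in \mathrm{Hom}(\Bbbk_{2J}[-1], \Bbbk_{\{2t_0\}}) = H^1(C_2; \Bbbk).$$
\end{enumerate}
\end{lemma}
\begin{proof}
The K\"unneth isomorphism $f_!\SG \boxtimes f_!\SG \to (f \times f)_!(\SG \boxtimes \SG)$ is equivariant, as one sees on a $c$-soft resolution of $\SG$. Hence both sides of (1) are the direct image of the same sheaf on $(M \times \bR^2)^2$ under the sum of the four real coordinates. In the same way, squares commute with $\star$. This proves (2), because the square of the restriction $\Bbbk_{[-\ell, \infty)} \to \Bbbk_{[0, \infty)}$ is the restriction $\Bbbk_{[-2\ell, \infty)} \to \Bbbk_{[0, \infty)}$.

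For (3), the fibers of addition on $I^2$ are open intervals. For (4), the fiber of $J^2$ over $2t_0$ is an open interval on which $C_2$ acts by reflection, and the morphism is restriction from compactly supported cochains to the midpoint. Its cone is $\Bbbk[C_2]$, coming from the two halves of the interval. This is the nonsplit extension of $\Bbbk$ by $\Bbbk$, whose class is $u$.
\end{proof}

\subsection{Rotation by a quarter turn}\label{sec:quarter}
Let $W = \bR^k$ with coordinate $q$, and let $Z$ be a manifold. Let $C_2$ act by $-1$ on $W$ and trivially on $Z$. In this subsection and the next, we consider $\SG \in \cT^{C_2}(W \times Z)$ such that
\begin{equation}\label{eq:ball}
(q, z, t; \xi, \zeta, \tau) \in \dot{SS}(\SG) \quad \Longrightarrow \quad \tau > 0, \quad |q|^2 + |\xi/\tau|^2 \leq R^2.
\end{equation}
In particular $\SG$ vanishes for $|q| > R$.

An invariant closed set $K \subset W \times W \times \bR$ acts on $\cT^{C_2}(W \times Z)$ as a convolution kernel. We write $K \circ \SG$ for the result. Its stalks are
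$$(K \circ \SG)_{(q, z, t)} = \Gamma_c\big(\{(q', z, t') \mid (q, q', t - t') \in K\};\ \SG\big).$$
An inclusion $K' \subset K$ induces a restriction map $K \circ \SG \to K' \circ \SG$. The set $K_0 = \{q = q',\ t \geq 0\}$ acts as the identity. If $K = \{t \geq S(q, q')\}$ with $S$ continuous, then \eqref{eq:tam} gives
\begin{equation}\label{eq:graph}
(K \circ \SG)_{(q, z, t)} \simeq \Gamma_c(W; f^{-1}\SG), \qquad f(q') = (q', z, t - S(q, q')).
\end{equation}

Let $\Phi$ be the Fourier transform of \cite{Tam}, given by the set $\{t \geq -q \cdot q'\}$. This set contains $K_0$, so there is a natural transformation $\rho: \Phi \to \mathrm{id}$.

\begin{proposition}\label{prop:quarter}
If $\SG$ satisfies \eqref{eq:ball} and $\ell > \pi R^2/4$, then there is an equivariant morphism $\alpha: T_{-\ell}\SG \to \Phi(\SG)$ with $\rho \circ \alpha = \ct_\ell$.
\end{proposition}
\begin{proof}
For $0 < \phi < \pi$, consider the generating function of the rotation by $\phi$:
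$$S_\phi(q, q') = \frac{(|q|^2 + |q'|^2)\cos\phi - 2q \cdot q'}{2\sin\phi} = \frac{|q - q'|^2}{2\sin\phi} - \frac{|q|^2 + |q'|^2}{2}\tan\frac{\phi}{2}.$$
It satisfies $S_{\pi/2} = -q \cdot q'$, $S_\phi(q, q) \leq 0$, and
\begin{equation}\label{eq:HJ}
\partial_\phi S_\phi = -\tfrac12\big(|q'|^2 + |\partial_{q'}S_\phi|^2\big).
\end{equation}
Choose $h$ with $R^2/2 < h < 2\ell/\pi$, choose $R' > R$, and define
$$K_\phi = \{t \geq S_\phi(q, q') + h(\phi - \pi/2)\}, \qquad K^\wedge = \{t \geq R'|q - q'| - \ell\}.$$
For $0 < \phi \leq \pi/2$ we have $K_0 \subset K_\phi$, and $K_{\pi/2}$ is the kernel of $\Phi$.

Since $\SG$ vanishes for $|q'| > R$, we may intersect all kernels with $\{|q'| \leq R\}$. On this region, with $\varrho = |q - q'|$,
$$S_\phi \geq \Big(\frac{1}{2\sin\phi} - \tan\frac{\phi}{2}\Big)\varrho^2 - \frac32 R^2\tan\frac{\phi}{2}.$$
For a sufficiently small $\phi_0 > 0$, the right side is at least $R'\varrho - (\ell - h\pi/2)$ for all $\varrho \geq 0$. Then $K_{\phi_0} \subset K^\wedge$.

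Let $\widetilde K$ be the union of the sets $K_\phi \times \{\phi\}$ over $\phi \in [\phi_0, \pi/2]$. Define $\widetilde K \circ \SG$ by taking the direct image along $\phi$ as well. Restrictions to closed invariant subsets give equivariant morphisms
\begin{equation}\label{eq:zigzag}
T_{-\ell}\SG \xleftarrow{\ \beta_1\ } K^\wedge \circ \SG \longrightarrow K_{\phi_0} \circ \SG \xleftarrow{\ \beta_2\ } \widetilde K \circ \SG \longrightarrow \Phi(\SG),
\end{equation}
where $\beta_1$ is restriction to $\{q = q',\ t \geq -\ell\}$. Every term maps to $\SG$, by restriction to $K_0$ or to $K_0 \times [\phi_0, \pi/2]$. These maps are compatible with the arrows of \eqref{eq:zigzag}, and at the two ends they are $\ct_\ell$ and $\rho$. So it suffices to show that $\beta_1$ and $\beta_2$ are isomorphisms. We check this on the stalk at $(q, z, t)$ using \eqref{eq:graph}.

For $\beta_1$, let $f(q') = (q', z, t + \ell - R'\varrho)$. The map on stalks is the restriction $\Gamma(W; f^{-1}\SG) \to (f^{-1}\SG)_q$. For $q' \neq q$, a covector in $\dot{SS}(\SG)$ pulls back to $\xi - \tau R'\,d\varrho$. Its radial component is strictly negative, because $|\xi| \leq R\tau$. Hence $f$ is non-characteristic there and $d\varrho \notin SS(f^{-1}\SG)$. By the Morse lemma, restriction from $W$ to any ball centered at $q$ is an isomorphism. So is restriction to the stalk.

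For $\beta_2$, let $f(q', \phi) = (q', z, t - S_\phi(q, q') - h(\phi - \pi/2))$ on $W \times (0, \pi)$. A covector in $\dot{SS}(\SG)$ pulls back to
$$(\xi - \tau\,\partial_{q'}S_\phi)\,dq' - \tau(\partial_\phi S_\phi + h)\,d\phi.$$
If the first term vanishes, then \eqref{eq:HJ} and \eqref{eq:ball} give $\partial_\phi S_\phi + h \geq h - R^2/2 > 0$. So $f$ is non-characteristic. Moreover, the proper direct image $\SP$ of $f^{-1}\SG$ on $(0, \pi)$ has only nonpositive multiples of $d\phi$ in its singular support. The map on stalks is $\Gamma([\phi_0, \pi/2]; \SP) \to \SP_{\phi_0}$. Its fiber $\Gamma_c((\phi_0, \pi/2]; \SP)$ vanishes by \eqref{eq:morse} with the orientation reversed.
\end{proof}

\subsection{Rotation by a half turn}
For any equivariant sheaf $\SG$ on $W \times Z \times \bR$, let $\SG_0 = \SG \otimes \Bbbk_{\{q = 0\}}$. The group fixes $\{q = 0\}$ pointwise and is abelian. So its generator acts as an equivariant automorphism $\varsigma$ of $\SG_0$, with $\varsigma^2 = \mathrm{id}$. Define a natural transformation
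$$\theta = \gys \circ \varsigma \circ \res: \SG \longrightarrow \SG[k].$$
By \eqref{eq:euler},
\begin{equation}\label{eq:theta}
\theta \circ \theta = \gys \circ \varsigma \circ u^k \circ \varsigma \circ \res = u^{2k}.
\end{equation}
If $\SG$ is a shift of the rank one constant sheaf on an invariant open set, then $\varsigma = \mathrm{id}$, and therefore $\theta = u^k$.

\begin{proposition}\label{prop:half}
If $\SG$ satisfies \eqref{eq:ball} and $\ell > \pi R^2/4$, then there is an equivariant morphism $\eta: T_{-2\ell}\SG \to \SG[-k]$ with $\ct_{2\ell} = \theta \circ \eta$. Consequently
$$\theta \circ \ct_{2\ell} = u^{2k}\eta.$$
\end{proposition}
\begin{proof}
Take $\alpha$ from Proposition \ref{prop:quarter}, and let $\alpha_2 = \Phi(\alpha) \circ T_{-\ell}\alpha: T_{-2\ell}\SG \to \Phi^2(\SG)$. Put $\rho_2 = \rho \circ \Phi(\rho)$. Since $\Phi$ commutes with continuation maps,
$$\rho_2 \circ \alpha_2 = \rho \circ \ct_\ell \circ T_{-\ell}\alpha = \ct_{2\ell}.$$

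The kernel of $\Phi^2$ is the $!$-direct image along $q'$ of the constant sheaf on $\{t + q' \cdot (q + q'') \geq 0\}$. A closed half-space has no compactly supported cohomology. So this kernel is $\Bbbk_{K_\pi}[-k]$, where $K_\pi = \{q'' = -q,\ t \geq 0\}$. Thus $\Phi^2(\SG) \simeq (-1)^{-1}\SG[-k]$. The equivariant structure gives an isomorphism $\SG \simeq (-1)^{-1}\SG$ of equivariant sheaves, whose restriction to $\{q = 0\}$ is $\varsigma$.

The transformation $\rho_2$ is induced by an equivariant morphism of kernels $\Bbbk_{K_\pi}[-k] \to \Bbbk_{K_0}$. The intersection $K_\pi \cap K_0 = \{0\} \times [0, \infty)$ has codimension $k$ in $K_0 \cong W \times [0, \infty)$. By adjunction and the Thom isomorphism,
$$\mathrm{Hom}(\Bbbk_{K_\pi}[-k], \Bbbk_{K_0}) = \mathrm{Hom}(\Bbbk_{K_\pi \cap K_0}[-k], \Bbbk_{K_0}) = H^0(C_2; \Bbbk) = \Bbbk.$$
The generator is restriction to $K_\pi \cap K_0$ followed by the Gysin morphism. Under the identification $\Phi^2(\SG) \simeq \SG[-k]$, it induces $\theta$. Hence $\rho_2 = \kappa\theta$ for some $\kappa \in \Bbbk$, and we take $\eta = \kappa\alpha_2$. The last formula follows from \eqref{eq:theta}.
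\end{proof}

\subsection{Upper bound on divisibility}
\begin{proof}[Proof of Theorem \ref{thm:short}]
Suppose $\ell > \pi D^2/8$. Consider the partial diagonal $X_1 = \{y_1 = y_2\} \subset X^2$, which has codimension $d$. We identify it with $W \times Z$, where $Z = \bR^k \times Y$, by
$$q = (x_1 - x_2)/\sqrt2, \qquad z = \big((x_1 + x_2)/\sqrt2,\ y_1\big).$$
The exchange of the factors acts by $-1$ on $W$ and trivially on $Z$.

Apply Lemma \ref{lem:periodic} along the fibers of addition. It shows that every covector in $\dot{SS}(\SF^{(2)})$ has the form $(\tau p_1, \tau\zeta_1, \tau p_2, \tau\zeta_2, \tau)$ with $\tau > 0$ and $(x_i, p_i) \in B$. So the restriction $\SG$ of $\SF^{(2)}$ to $X_1 \times \bR$ is non-characteristic. On $\dot{SS}(\SG)$ we have
$$|q|^2 + |\xi/\tau|^2 = \tfrac12\big(|x_1 - x_2|^2 + |p_1 - p_2|^2\big) \leq D^2/2.$$
Thus $\SG$ satisfies \eqref{eq:ball} with $R^2 = D^2/2$, and $\ell > \pi R^2/4$. Let $\eta$ be given by Proposition \ref{prop:half}.

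Let $\res_1$ and $\gys_1$ be the restriction and Gysin morphisms for $X_1 \subset X^2$. Define
$$\Theta = \gys_1 \circ \theta \circ \res_1, \qquad H = \gys_1 \circ \eta \circ \res_1: T_{-2\ell}\SF^{(2)} \longrightarrow \SF^{(2)}[d - k].$$
Here $\Theta$ is a natural transformation of degree $k + d$ on all of $Sh^{C_2}(X^2 \times \bR)$. Proposition \ref{prop:half} gives
\begin{equation}\label{eq:key}
\Theta \circ \ct_{2\ell} = u^{2k}H \quad \text{on } \SF^{(2)}.
\end{equation}

Write $\SA = \langle \SF', \SF\rangle$. Let $v_0 = \langle e', e\rangle = \ct_\ell \circ v$ be the given local section over $J$, and suppose its germ at $t_0$ is nonzero. Choose $\lambda: \SA \to \Bbbk_{\{t_0\}}$ such that $\lambda \circ v_0$ is the restriction $\Bbbk_J \to \Bbbk_{\{t_0\}}$. By Lemma \ref{lem:square}(1), applying $\langle \SF'^{(2)}, -\rangle$ makes $\Theta$ and $H$ act on $\SA^{(2)}$. We keep the same names for the induced maps.

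The source of $e^{(2)}$ is $\Bbbk_{U^2 \times 2I}[-1]$, by Lemma \ref{lem:square}(3). On this sheaf $\Theta = \gys_1 \circ u^k \circ \res_1 = u^{k+d}$. Naturality gives $\Theta \circ e^{(2)} = u^{k+d}e^{(2)}$. Since $v_0^{(2)} = \langle e'^{(2)}, e^{(2)}\rangle$, it follows that $\Theta \circ v_0^{(2)} = u^{k+d}v_0^{(2)}$. By Lemma \ref{lem:square}(4),
$$\lambda^{(2)} \circ \Theta \circ v_0^{(2)} = u^{k+d}(\lambda \circ v_0)^{(2)} = u^{k+d+1} \neq 0.$$
On the other hand, $v_0^{(2)} = \ct_{2\ell} \circ v^{(2)}$ by Lemma \ref{lem:square}(2). So \eqref{eq:key} gives
$$\lambda^{(2)} \circ \Theta \circ v_0^{(2)} = u^{2k}\big(\lambda^{(2)} \circ H \circ v^{(2)}\big).$$
The last factor belongs to
$$\mathrm{Hom}\big(\Bbbk_{2J}[-1], \Bbbk_{\{2t_0\}}[d - k]\big) = H^{1 + d - k}(C_2; \Bbbk),$$
which is zero because $k \geq d + 2$. This is a contradiction.
\end{proof}

\begin{remark}\label{rem:degree}
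In the degree $1 + d - k$, the term $k$ is the shift produced by the half turn. The term $d$ counts the directions that are not rotated, and the term $1$ comes from the square of an interval. In our application the doubling parameter $s$ is one of the unrotated directions. So $d = m + 1$, which leads to the condition $k \geq m + 3$.
\end{remark}

\section{Examples and Applications}

\subsection{Extremal Lagrangians}
We compute periods with the primitive $\lambda_0 = \frac12(x\,dp - p\,dx)$, which differs from $-p\,dx$ by an exact form.

\begin{example}\label{ex:Q}
Under $(\phi, x) \mapsto e^{i\phi}x$, the form $\lambda_0$ pulls back to $\frac12 r^2d\phi$ on $\bR \times S^{n-1}(r)$. The only identifications are generated by $(\phi, x) \sim (\phi + \pi, -x)$. So $Q_n(r)$ is an embedded Lagrangian of diameter $2r$. For $n \geq 2$ the sphere is connected, and the group of periods is $(\pi r^2/2)\bZ$.
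\end{example}

\begin{example}\label{ex:P}
On the submanifold
$$P_k(r) = \{(z, e^{i\phi}\bar z) \mid z \in \bC^k,\ |z| = r,\ \phi \in \bR/2\pi\bZ\} \subset \bC^k \times \bC^k,$$
we again have $\lambda_0 = \frac12 r^2d\phi$. So $P_k(r)$ is an embedded Lagrangian whose group of periods is $\pi r^2\bZ$.
\end{example}

\begin{example}\label{ex:W}
Consider the sector of radius $r$ and angle $\pi - \delta$ in $\bC$. Let $\gamma$ be its boundary, with the two outer corners rounded from the inside. Then $\{\gamma(\sigma)x \mid x \in \bR^n,\ |x| = 1\}$ is an immersed Lagrangian sphere of diameter at most $2r$. Its only double point is the origin. The Reeb chord of its Legendrian lift has length equal to the area enclosed by $\gamma$, which can be arbitrarily close to $\pi r^2/2$.
\end{example}

\subsection{Reeb chords and capacities}
\begin{proof}[Proof of Theorem \ref{thm:chord}]
Let $a$ be the length of the shortest Reeb chord, and let $0 < \ell < a$. Apply Theorem \ref{thm:long}, and write $X = \bR^k \times Y$ with $Y = \bR^m \times (0, a)$. By \eqref{eq:movie}, the sheaf $\SF$ satisfies the hypothesis of Theorem \ref{thm:short}, with $d = m + 1$ and with $B$ the projection of $\Lambda$ to $\bC^k$. Hence $\ell \leq \pi D^2/8$. Letting $\ell$ tend to $a$ proves the theorem.
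\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:diam} and \ref{thm:cylinder}]
Let $L \subset \bC^k \times \bC^m$ with $k \geq m + 3$, and let $D$ be the diameter of its projection to $\bC^k$. If $A_{\min}(L) > 0$, apply Theorem \ref{thm:chord} to the Legendrian lift from Section \ref{sec:geom}. This gives $A_{\min}(L) \leq \pi D^2/8$.

Taking $m = 0$ and using Example \ref{ex:Q} proves Theorem \ref{thm:diam}. For $L \subset B^{2k}(r) \times \bC^m$ we have $D < 2r$, so the capacity is at most $\pi r^2/2$. The Lagrangians $Q_{k+m}(r')$ with $r' < r$ give the reverse inequality.

If $k \leq m$, multiply $P_k(r')$ by $m - k$ circles of radius $r'$. The result lies in $B^{2k}(r) \times \bC^m$ and has $A_{\min} = \pi r'^2$. The upper bound $\pi r^2$ follows from the inclusion in the cylinder $B^2(r) \times \bC^{k+m-1}$ \cite{Sikorav,Chekanov}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ball}]
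For $n \geq 3$ this is Theorem \ref{thm:cylinder} with $m = 0$. For $n = 2$, the lower bound is Example \ref{ex:Q}, and we recall how the upper bound follows from \cite{CM}. Suppose $L \subset B^4(r)$ has group of periods $a\bZ$ with $2a > \pi r^2$. Since $H^1(L; \bR) \neq 0$, the surface $L$ has a metric of nonpositive curvature. Embed $B^4(r)$ in $\mathbb{CP}^2$ with lines of area $2a$. All disks in $\mathbb{CP}^2$ with boundary on $L$ still have area in $a\bZ$. But Theorem \ref{thm:CM} gives one with area in $(0, 2a/3]$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:chord}]
For (1), take $b$ larger than $\pi D^2/8$ plus the oscillation of $t$ on $\Lambda$. Then $\Lambda$ embeds in $\bC^n \times \bR/b\bZ$, and every chord of length at most $\pi D^2/8$ in the quotient lifts to a chord of $\Lambda$. Apply Theorem \ref{thm:chord}. Optimality follows from Example \ref{ex:W}.

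For (2) we use Mohnke's construction \cite{Mohnke}. We may assume that $\Lambda$ is connected. Let $\varphi^\sigma$ be the Reeb flow of $\lambda_0$ on the boundary of the domain, and suppose $\Lambda$ has no chord of length at most $\pi D^2/8$. By compactness, it has no chord of length at most $T$ for some $T > \pi D^2/8$. The map
$$(\varrho, \sigma, z) \longmapsto \sqrt{\varrho}\,\varphi^\sigma(z)$$
embeds $(0, 1] \times [0, T] \times \Lambda$ in the domain and pulls $\lambda_0$ back to $\varrho\,d\sigma$. Choose a simple closed curve in the rectangle that encloses area $T' > \pi D^2/8$. It gives a closed Lagrangian of diameter at most $D$ with $A_{\min} = T'$. This contradicts Theorem \ref{thm:diam}.

Finally, in the round sphere of radius $r$, the shortest Reeb chord of the real equator has length $\pi r^2/2$. So the constant in (2) is optimal.
\end{proof}

\end{document}
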